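# Corner and splash singularities for smooth α-SQG patches in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently small $\alpha>0$, we prove that the unforced $\alpha$-SQG patch problem in the whole plane develops singularities in finite time from $C^\infty$ data. A single bounded, simply connected patch can form a corner. Two patches that start at positive distance can collide at a point. The blow-up rate can be prescribed, and can be arbitrarily fast.

## 1. Introduction

The $\alpha$-SQG equation is
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u(z)=\int_{\mathbb R^2}\frac{(z-z')^\perp}{|z-z'|^{2+2\alpha}}\,\omega(z')\,dz',\tag{1}$$
where $(v_1,v_2)^\perp=(v_2,-v_1)$. A patch solution is a weak solution that is a linear combination of indicator functions of bounded domains. For $\alpha=0$, the Euler equation, smooth patches stay smooth [Ch, BeC]. For $0<\alpha<1/2$ the problem is locally well posed for patches with disjoint $H^3$ boundaries [G, KYZ].

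The central question is whether such patches can become singular. Numerical experiments [CFMR] suggested that two patches can collide while their curvature blows up. The best rigorous results are the following.

* A collision, or *splash*, requires a loss of boundary regularity. This was proved in various forms by Gancedo–Strain [GS], Kiselev–Luo [KL] and Jeon–Zlatoš [JZ1]. As [KL] points out, rigorous examples of a splash have been missing.
* In the half-plane, patches touching the wall can blow up, for $\alpha<1/24$ by [KRYZ] and for $\alpha<1/6$ by [GP].
* Jeon–Zlatoš [JZ2] carried that scenario to the plane for $\alpha\le1/6$. Their patches touch their mirror images from the start.
* Gómez-Serrano–Pasquariello [GSP] constructed unbounded self-similar fronts that form a corner, for $7/8<\alpha<1$ in our normalization.

For bounded patches with smooth disjoint boundaries in the plane, the question has remained open for every $\alpha>0$; see [GSP, CS]. We settle it for small $\alpha$.

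**Theorem 1.** *There are $\alpha_0,C_0>0$ with the following property. Let $0<\alpha<\alpha_0$ and $T=\alpha^2$. Let $\tau\in C^\infty(\mathbb R)$ be nonnegative, and put $\rho(t)=\rho_0e^{-1/\tau(t)}$, with $\rho=0$ where $\tau=0$. Suppose $\rho_0>0$ is small enough, depending on $\alpha$ and $\tau$.*

**(a) Corner.** *There is a weak solution $\omega=1_{D(t)}$ of (1) on $[-T,T]$, where $D(t)$ is a bounded Jordan domain whose boundary is continuous in time and has chord-arc constant at most $C_0$, such that:*

* *On $\{t:\rho(t)>0\}$ the boundary is $C^\infty$ in space and time, and its maximal curvature lies between $C_0^{-1}/\rho(t)$ and $C_0/\rho(t)$.*
* *If $\rho(t)=0$, the boundary is piecewise $C^1$ with exactly one corner. Its angle $\gamma_\alpha\in(\frac\pi2-C_0\alpha,\frac\pi2)$ depends only on $\alpha$.*

**(b) Splash.** *There is a weak solution $\omega=1_{D(t)}+1_{-D(t)}$ on $[-T,T]$, with $D(t)$ as in (a), except that the corner is a right angle located at the origin. Moreover,*
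$$C_0^{-1}\rho(t)\le\operatorname{dist}(D(t),-D(t))\le C_0\rho(t).$$
*When $\rho(t)=0$ the two patches touch only at the origin. Outside any ball about the origin, their boundaries are bounded in $C^4$ uniformly in time.*

Taking $\tau(t)=t^2$ gives the main consequence.

**Corollary.** *For $0<\alpha<\alpha_0$ there is a bounded, simply connected $C^\infty$ patch whose evolution forms a corner in finite time. There are also two $C^\infty$ patches at positive distance whose evolution forms a splash singularity in the sense of [KL, Definition 1.1].*

By [KYZ], these are the unique $H^3$ patch solutions with their initial data, up to the singular time. We do not compute $\alpha_0$, we do not claim stability, and the SQG case $\alpha=1/2$ is not covered.

### Idea of the proof

Put $\beta=2\alpha$. At distance $r$ from a right-angled corner, the larger scales generate a hyperbolic strain of size $r^{-\beta}/\beta$. All other interactions have size $r^{-\beta}$. So a corner rounded into a rectangular hyperbola of size $\rho$ is almost stationary. Its own time scale is of order $\rho^\beta$, so $\rho(t)$ can reach zero in finite time while changing slowly on that scale.

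The extraction of the strain goes back to Kiselev–Šverák [KS]. It was applied to corners in [EJ], and Elgindi [E] made it dominant through a small parameter. The cross in (b) is that of Bahouri–Chemin [BaC]. Denisov [D] studied a related merging of Euler patches, in infinite time and under an external strain.

There are three obstacles to correcting the hyperbola to an exact solution.

1. Perturbations grow forward in time on one side of the corner, and backward in time on the other. We therefore split the correction into two components and solve them in opposite time directions. The initial datum is an output of the construction.
2. Rotation of the corner is a neutral mode. We measure the correction relative to the direction of the strain it generates, which gives a strict contraction (Proposition 7).
3. The initial datum must be $C^\infty$. We prove this by estimating all derivatives along a vector field transverse to the flow (Section 6).

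## 2. Setting

Throughout, $\beta=2\alpha$ is small. Constants $C$ and $O(\cdot)$ are independent of $\beta$ and $\rho$. A prime denotes evaluation at a second point $x'$. We fix a smooth even cutoff $\chi$, supported in $(-1,1)$, equal to $1$ on $[-\frac12,\frac12]$ and nonincreasing on $[0,1]$.

### 2.1. The contour equation

Identify $\mathbb R^2$ with $\mathbb C$, and write $z\times z'=\operatorname{Im}(\bar zz')$. If $\partial D$ is oriented clockwise, $1_D$ generates the velocity $\beta^{-1}\oint|z-z'|^{-\beta}dz'$.

Let $\sigma=0$ in case (a) and $\sigma=1$ in case (b). For $\sigma=0$ we use a translating frame in which the velocity vanishes at the origin. After multiplying the time variable by $(1+\sigma)/\beta^2$, a parametrization $z(t,x)$ of $\partial D$ must satisfy
$$(z_t-u)\times z_x=0,\qquad u=\beta^2\oint K\,dz',\qquad K=\frac{|z-z'|^{-\beta}-|\sigma z+z'|^{-\beta}}{(1+\sigma)\beta}.\tag{2}$$

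**Lemma 2.** *There is $\gamma=\frac\pi2+O(\beta)$ such that $u$ is tangent to the boundary of every infinite wedge with vertex $0$ and angle $\gamma$. We have $\gamma=\frac\pi2$ if $\sigma=1$, and $\gamma<\frac\pi2$ if $\sigma=0$.*

*Proof.* Only the opposite ray contributes to the normal velocity. If $\sigma=1$, then $K=0$ for $z\perp z'$. If $\sigma=0$, the contribution is a multiple of
$$I(\gamma)=\int_0^\infty\big(|e^{i\gamma}-\lambda|^{-\beta}-\lambda^{-\beta}\big)\,d\lambda .$$
We have $0>I(\pi/2)\ge-\frac\beta2\int_0^\infty\lambda^{-\beta}\log(1+\lambda^{-2})\,d\lambda\ge-C\beta$. Also
$$\frac{dI}{d\gamma}=-\beta\sin\gamma\int_0^\infty\lambda|e^{i\gamma}-\lambda|^{-2-\beta}d\lambda\le-2^{-2-\beta}\sin\gamma .$$
So $I$ has a zero in $(\frac\pi2-C\beta,\frac\pi2)$. ∎

The dependence of a corner's motion on its angle was studied in [JJ].

### 2.2. Coordinates

Until Section 7, $\rho$ is a smooth *positive* function on $\mathbb R$. It equals a constant $\ge\rho_1>0$ for $|t|\ge1$, and it satisfies
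$$\rho\le\beta,\qquad|\dot\rho|\le\beta^2\rho^{1-\beta/2},\qquad|\partial_t^n\rho|\le C_{n,\eta}\,\rho^{1-\eta}\quad(n\ge1,\ 0<\eta<1).\tag{3}$$
A bound is called **uniform** if it may depend on $\beta$, $\rho_1$ and the $C_{n,\eta}$, but not on $\inf\rho$.

Let $\mathbb T=\mathbb R/8\mathbb Z$. Fix a simple closed clockwise curve $z_0:\mathbb T\to\mathbb C$ with
$$z_0(x)=|x|\cos\tfrac\gamma2+ix\sin\tfrac\gamma2\qquad(|x|\le3).$$
For $x\ne0$ we require it to be smooth and regular, with $\operatorname{Re}z_0>0$. We take it to be a linear image of a curve independent of $\beta$. Fix also an even function $r_0$, smooth away from $0$, with $r_0=|x|$ for $|x|\le3$, $r_0\ge3$ elsewhere, and $|\partial_xr_0|\le1$. Define
$$r=(r_0^2+\rho^2)^{1/2},\qquad d\xi=\frac{dx}r,\qquad\partial=r\partial_x=\partial_\xi,\qquad a=\beta r^{-\beta},\qquad\nu=\frac{r_t}r .$$
The derivative $\partial_t$ is taken at fixed $x$, so $[\partial_t,\partial]=\nu\partial$. Note that $a\ge\beta/C$ and $\partial a=O(\beta a)$. For $|x|\le3$ we have $x=\rho\sinh\xi$ and $r=\rho\cosh\xi$.

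We look for a curve $z=Z(t,x,f(t,x))$, where
$$Z(t,x,f)=\rho\cosh\big(\xi+i(\tfrac\gamma2+f)\big)=r\cos(\tfrac\gamma2+f)+ix\sin(\tfrac\gamma2+f)\qquad(|x|\le2).$$
For $|x|\ge3$ we put $Z=z_0+ifr_0\partial_xz_0$, and in between we interpolate with a fixed cutoff.

For small $f$, all derivatives of $Z$ in $(\xi,f)$ are $O(r)$, and $|Z_f\times\partial Z|\ge r^2/C$. By (3),
$$\nu,\ Z_t/r=O(\beta a\rho/r),\quad\text{together with all their derivatives in }(\xi,f).\tag{4}$$
The curve $Z(t,\cdot,0)$ is bi-Lipschitz with an absolute constant, and $z_x-Z_x(t,x,0)=O(|f|+|\partial f|)$. Hence, if $f$ and $\partial f$ are small,
$$C^{-1}|x-x'|\le|z-z'|\le C|x-x'|,\qquad r/C\le\operatorname{Re}z\le|z|\le Cr.\tag{5}$$

### 2.3. Norms

The *window* at $x$ is the $\xi$-interval of radius $2$ about $x$. Let $|h|_{k,x}$ be the $H^k(d\xi)$ norm of $h$ on this window, and put
$$\|h\|_{k,\mu}=\sup_x|h|_{k,x}/\mu(x),\qquad\|h\|_k=\|h\|_{k,1}.$$
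A weight $\mu=\mu(t,r)$ is **moderate** if
$$(r/r')^{1/2}\le\mu'/\mu\le(r'/r)^{\beta/2}\qquad\text{whenever }r\le r'.$$
In particular $|\partial\mu|\le\mu/2$.

We write $h\in\mathcal T^k$ if $\sup_t\|h\|_{k,r^{-\eta}}$ is uniformly bounded for each $\eta>0$. A **coefficient** is a smooth function of $t$, $x$ and possibly other variables, such that

* the function and its derivatives in $\xi$ and the other variables are $O(1)$;
* its derivatives involving $t$ are uniformly $O(r^{-\eta})$ for each $\eta>0$.

By (3) and (4), the functions $Z/r$, $x/r$ (for $|x|\le3$), $\nu/(\beta a)$ and $Z_t/(\beta ar)$ are coefficients.

### 2.4. The unknown

Our unknown is a pair $W=(W^+,W^-)$ of real functions. It determines $f$ through
$$B=1+\partial,\quad w^\pm=B^{-1}W^\pm,\quad f=s_+w^++s_-w^-,\quad s_\pm=\frac12\pm\chi(x/4)\frac{xr}{x^2+r^2}.$$
The operator $B^{-1}$ is convolution in $\xi$ with $e^{-y}1_{y>0}$. It gains one derivative in $\|\cdot\|_{k,\mu}$ and in $\|\cdot\|_{k,(1+a)\mu}$, for every moderate $\mu$. For $|x|\le2$ we have $s_\pm=\frac12(1\pm\tanh2\xi)$, so
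$$\partial s_\pm=\pm2s_\pm-2\tanh(2\xi)\,s_\pm.\tag{6}$$

Define an average over the scales larger than $r$ by
$$\langle h\rangle(r)=c_\beta\,\beta r^\beta\int_0^\infty\big(1-\chi(\tfrac s{2r})\big)\chi(s)\,h(s)\,\frac{ds}{s^{1+\beta}}.$$
Here $c_\beta\in[1,2^\beta]$ is chosen so that $\langle1\rangle$ would equal $1$ without the factor $\chi(s)$. Then $a(1-\langle1\rangle)=O(\beta)$, with all $\xi$-derivatives. Differentiation gives
$$r\frac d{dr}\langle h\rangle=\beta\int_1^2\varphi(\lambda)\big(\langle h\rangle(r)-(\chi h)(\lambda r)\big)\,d\lambda,\tag{7}$$
where $\varphi=-c_\beta\lambda^{-\beta}\partial_\lambda[\chi(\lambda/2)]$ is a smooth probability density. The angle by which the strain is rotated will be
$$\theta=\theta[W]=\tfrac12\big\langle W^+(s)-W^-(-s)\big\rangle .$$
Let $\mathbf e=(1,-1)$. A constant $W=\vartheta\mathbf e$ corresponds to rotating the corner by $\vartheta$.

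Finally, define
$$\Lambda h(\xi)=\int\chi(y)\operatorname{sgn}(y)|y|^{-1-\beta}\big(h(\xi+y)-h(\xi)\big)\,dy .$$
This operator is skew-adjoint, has order $\beta$, commutes with $\partial$ and annihilates constants. By Minkowski's inequality, with larger windows on the right,
$$|\Lambda h|_{k,x}\le C|\partial h|_k,\qquad|\Lambda h|_{k,x}\le C|h|_k^{1/2}|\partial h|_k^{1/2}.\tag{8}$$

## 3. Nonlinear operators of order zero

Fix a small absolute $\delta_0$. Let $W\mapsto\Phi[W]$ be a time-dependent map, defined for $\|W\|_2<\delta_0$ and smooth from $H^k$ to $H^k$ for all $k\ge2$. We call $\Phi$ **admissible** if it has the following three properties. In the first two, $\|W\|_4<\delta_0$ and $\mu$ is any moderate weight.

**(A1)** $\|\Phi[W]\|_4\le C$, and for $k=2,3,4$,
$$\|D\Phi[W]H\|_{k,\mu}\le C\|H\|_{k,\mu},\qquad\|D^2\Phi[W](H,\tilde H)\|_{k,\mu}\le C\|H\|_{k,\mu}\|\tilde H\|_k .$$

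**(A2)** There is a bounded multiplier $M=M[W]$ such that, for each $\varepsilon>0$,
$$\|\partial^3(D\Phi[W]H)-M\partial^3H\|_{0,\mu}\le\varepsilon\|H\|_{3,\mu}+C_\varepsilon\|H\|_{2,\mu}.$$

**(A3)** For $Y=\partial_t$ or $Y=\partial$, define $\Phi_Y$ by $Y(\Phi[W])=D\Phi[W]YW+\Phi_Y[W]$. Then $\Phi$, all maps obtained by iterating $\Phi\mapsto\Phi_Y$, and all their Fréchet derivatives send arguments in $\mathcal T^k$ to $\mathcal T^k$, for each $k\ge2$.

Testing (A2) on rapidly oscillating functions shows that
$$\sup|M|\le C\sup_{\|H\|_3\le1}\|D\Phi[W]H\|_3 .\tag{9}$$
We call $\Phi$ **regular** if both $\Phi$ and $W\mapsto\partial(\Phi[W])$ are admissible. By the Leibniz rule, both classes are closed under sums and products. A coefficient evaluated at $(w,\partial w)$ is admissible, and one evaluated at $w$ is regular.

For $y=\xi'-\xi\in[-1,1]$ put $\Delta h=(h'-h)/y$. A **two-point expression** $g$ is a coefficient evaluated at $y$ and at the *blocks*
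$$w,\quad w',\quad\partial w,\quad(\partial w)',\quad\Delta w .$$
Its value at $y=0$ is denoted by $g_0$. We also put
$$\kappa(x,x')=\min(r/r',r'/r)^{3/4}+\big(\beta+1_{|x'|\ge1/2}\big)(r/r')^\beta\,1_{r'\ge r}.$$

**Lemma 3.**

1. *Let $m$ be supported in $(-1,1)$, with $|(y\partial_y)^im|\le C_i|y|^{-1/2}$. For two-point expressions $g,\tilde g$, the following maps are admissible:*
$$\int m\,g\,dy,\qquad\int m\,\frac{(g-g_0)(\tilde g-\tilde g_0)}y\,dy .$$
2. *Suppose $G$ and its derivatives in $\xi$, $\xi'$ and the unknowns are $O(\kappa)$. Suppose its derivatives involving $t$ are uniformly $O(\kappa\min(r,r')^{-\eta})$ for each $\eta>0$. Then $\int_{\mathbb T}G(t,x,x',w,w',(\partial w)')\,d\xi'$ is regular.*
3. *If $\Phi_1,\Phi_2$ are admissible, so is $(1+a)^{-1}B^{-1}\big[(1+a)(\Phi_1\partial W^\pm+\Phi_2\Lambda W^\pm)\big]$.*

*Proof.* (1) We have $\Delta w=\int_0^1\partial w(\xi+sy)\,ds$. So for fixed $y$ the blocks are controlled in $H^k$, and their $y$-derivatives in $H^{k-1}$, by the local $H^k$ norm of $W$. Thus $g-g_0$ is $O(1)$ in $H^k$ and $O(|y|)$ in $H^{k-1}$. The same holds for its Fréchet derivatives. Now (A1) follows from
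$$\|h_1h_2\|_{H^k}\le C\big(\|h_1\|_{H^k}\|h_2\|_{H^{k-1}}+\|h_1\|_{H^{k-1}}\|h_2\|_{H^k}\big),\qquad k\ge2 .$$

For (A2), note that $D\Phi[W]H$ is a sum of integrals $\int m(y)\,b(\xi,y)\,(\text{a block of }B^{-1}H)\,dy$. Since $W\in H^4$, each $b$ is bounded in $H^3$, and $\partial_yb$ is bounded away from $y=0$. Apply $\partial^3$. The result is controlled by $\|H\|_{2,\mu}$ unless all three derivatives fall on a block of type $\partial w$, $(\partial w)'$ or $\Delta w$. The first type gives the multiplier. For the other two, the region $|y|<\varepsilon$ contributes $C\varepsilon^{1/2}\|H\|_{3,\mu}$. The remaining region contributes $C_\varepsilon\|H\|_{2,\mu}$, after one integration by parts in $y$ in the case of $(\partial w)'$.

For (A3), write the integral in the variable $x'$ and let $Y$ act on both points at once. This operation commutes with restriction to the diagonal. For $Y=\partial$ it fixes $y$ and $d\xi'$. For $Y=\partial_t$ we have
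$$Yy=-y\bar\nu,\quad Y(d\xi')=-\nu'd\xi',\quad Y\Delta w=\Delta Yw+\bar\nu\Delta w,\quad[Y,B^{-1}]=-B^{-1}\nu\partial B^{-1},$$
where $\bar\nu=\int_0^1\nu(\xi+sy)\,ds$. So the derived maps are integrals of the same two forms. Their blocks obey the same estimates up to factors $r^{-\eta}$, and the proof of (A1) applies for every $k\ge2$.

(2) Each dyadic range of $r'$ has $\xi$-length $O(1)$. Hence $\int\kappa\mu'\,d\xi'\le C\mu$ for moderate $\mu$, which gives (A1). Derivatives in $\xi$ fall only on $G$ and on $w(x)$, which has one more derivative than $W$. This gives (A2) and regularity. For (A3), let $Y$ act on both points again.

(3) Property (A1) holds because $B^{-1}$ gains a derivative. Property (A2) follows from $\partial^3B^{-1}=\partial^2-\partial^2B^{-1}$ and (8). The computation in (1) shows that $[Y,\Lambda]$ is a smooth multiple of $\Lambda$ plus a linear integral of the first form in (1), with factors growing at most like $r^{-\eta}$. The same holds for iterated commutators. This gives (A3). ∎

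In particular $\theta$ is regular, and $\partial\theta$ is $\beta$ times an admissible map by (7). If $\phi$ is a coefficient, then $[\Lambda,\phi]W^\pm$ and $\Lambda(\phi w^\pm)$ are admissible by part (1).

## 4. Reduction to a forward–backward system

Call a map **small of order $l$** if it equals $(1+a)(\beta\Phi+\Psi)$, where $\Phi,\Psi$ are admissible and $\Psi$ vanishes to order $l$ at $W=0$.

**Proposition 4.** *There are maps $V$, $c$ and $R=(R^+,R^-)$, with $V-a$ and $c$ small of order 1 and $R$ small of order 2, that have the following two properties. First, if $W$ is small in $\|\cdot\|_4$ and solves*
$$\partial_tW^\pm+V\partial W^\pm+c\Lambda W^\pm\pm2a(W^\pm\mp\theta)=R^\pm\tag{10}$$
*on a time interval, then $z=Z(t,x,f)$ solves (2) there. Second, for small constants $\vartheta$,*
$$|R[\vartheta\mathbf e]|_{4,x}+|\partial_\vartheta R[\vartheta\mathbf e]|_{4,x}\le C\beta+Ca(\rho/r)^{1/2}.\tag{11}$$

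*Proof.* Split $u=u_{\rm loc}+u_{\rm reg}$, where
$$u_{\rm loc}=\frac\beta{1+\sigma}\int\chi(y)\big(|z-z'|^{-\beta}-r^{-\beta}\big)(\partial z)'\,dy .$$
Write $u_{\rm reg}-Z_t=v_0\,\partial Z+p_0Z_f$ with $v_0,p_0$ real. Since $\partial z=\partial Z+Z_f\partial f$, equation (2) becomes
$$f_t+v_0\partial f=p_0+N,\qquad N=\frac{u_{\rm loc}\times\partial z}{Z_f\times\partial Z}.\tag{12}$$

**Step 1: the strain.** In this step, $\equiv$ denotes equality modulo $\beta r(1+a)$ times a regular map.

For $r'\le Cr$, the kernel that replaces $K$ in $u_{\rm reg}$ is smooth, of size $O(r'^{-\beta}(1+|\log(r/r')|))$. For $r'\ge Cr$,
$$K=(z\cdot z')|z'|^{-2-\beta}+O(r^2r'^{-2-\beta}).$$
These bounds persist under differentiation in $\xi,\xi',f,f'$. Time derivatives cost only $\min(r,r')^{-\eta}$. Since $\beta^2r^{-\beta}=\beta a$, Lemma 3(2) gives
$$u_{\rm reg}\equiv\beta^2\int\big(1-\chi(\tfrac{x'}{2r})\big)\chi(x')\,\frac{z\cdot z'}{|z'|^{2+\beta}}\,dz'.$$

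On the support of the integrand put $x'=\pm s$, so that $s\ge r\ge\rho$. We may replace $z'$ by $se^{i\phi_\pm}$, where $\phi_\pm=\pm(\frac\gamma2+f(\pm s))$, because the relative error is $O(\rho^2/s^2)$. For $z'=se^{i\phi(s)}$,
$$\frac{z\cdot z'}{|z'|^{2+\beta}}\,dz'=\frac{z+\bar ze^{2i\phi}}{2s^{1+\beta}}\,ds+s^{-\beta}\,d\Big(\frac{iz\phi}2+\frac{\bar ze^{2i\phi}}4\Big).$$
Integrate the last term by parts. The derivative either hits a cutoff or produces a factor $\beta$, so the result is $\equiv0$ by the definition of $\kappa$. In the first term, the multiples of $z$ cancel between the two oppositely oriented rays. Using $\gamma=\frac\pi2+O(\beta)$, $c_\beta=1+O(\beta)$ and $a(1-\langle1\rangle)=O(\beta)$, we obtain
$$u_{\rm reg}\equiv ia\bar z(1+S),\qquad S=\big\langle\tfrac12(e^{2if(s)}+e^{-2if(-s)})-1\big\rangle .$$

The linear part of $S$ is $i\langle f(s)-f(-s)\rangle$. It differs from $2i\theta$ by $\beta$ times a regular map. Indeed, $s_\mp(\pm s)=O(\rho^4/s^4)$, and the average of $W^\pm-w^\pm=\partial w^\pm$ gains a factor $\beta$ by the same integration by parts.

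Let $\zeta_0=\xi+i\pi/4$. For $|x|\le2$ we have $Z_f=i\partial Z$. By (4), modulo $\beta(1+a)$ times a regular map,
$$v_0+ip_0=a(1+S)\frac{\sinh(\zeta_0-if)}{\sinh(\zeta_0+if)} .$$
Since $\operatorname{Re}\coth\zeta_0=\tanh2\xi$, it follows that on $|x|\le 2$
$$v_0-a\ \text{ is small of order 1},\qquad p_0-2a\theta+2a\tanh(2\xi)f\ \text{ is small of order 2}.\tag{13}$$
The same holds for their $\partial$-derivatives. For $|x|\ge1$ we have $a\le\beta$, and $v_0,p_0$ are $\beta$ times regular maps.

**Step 2: the singular part.** Put $\ell=|\Delta z|/r$ and
$$G=\frac{(\partial z)'\times\partial z}{(1+\sigma)\,Z_f\times\partial Z}.$$
Then
$$N=\beta a\int\chi(y)\Big[\frac{|y|^{-\beta}-1}\beta\,\ell^{-\beta}G+\frac{\ell^{-\beta}-1}\beta\,G\Big]dy .$$
Here $\ell$ is a coefficient evaluated at $(y,f,f',\Delta f)$, and it is bounded below by (5). The factor $G$ does not depend on $\Delta f$, is affine in $(\partial f)'$, and vanishes on the diagonal. So $N/(\beta a)$ is a sum of two admissible integrals $\int mg\,dy$, with $m=\chi(|y|^{-\beta}-1)/\beta$ and $m=\chi$.

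Put $F=(\partial f)'-\partial f$ and $h=\partial g/\partial(\partial f)'$. Differentiating at fixed $y$ gives
$$\partial g=g_{\partial f}\,\partial^2f+h\,\partial_yF+g_{\Delta f}\,F/y+(\text{a two-point expression}).$$
Both $g_{\Delta f}$ and $F$ vanish on the diagonal, so the third term has an admissible integral. For the second term,
$$\int mh\,\partial_yF\,dy=-\int(\partial_ym)\,hF\,dy-\int m(\partial_yh)F\,dy .$$
Since $h$ does not depend on $(\partial f)'$, the derivative $\partial_yh$ is a two-point expression plus $h_{\Delta f}\,((\partial f)'-\Delta f)/y$. So the last integral is admissible by Lemma 3(1). For the first choice of $m$, the singular part of $-\partial_ym$ is the kernel of $\Lambda$. It produces $h_0\Lambda\partial f$ plus an admissible term. Therefore
$$\partial N=-v_1\partial^2f-c\Lambda\partial f+N_1,\tag{14}$$
where each of $v_1$, $c$, $N_1$ is $\beta a$ times an admissible map.

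**Step 3: the splitting.** Put $L^\pm=(\partial_t+a\partial)w^\pm\pm2aw^\pm-2a\theta$. Then
$$\sum_\pm s_\pm L^\pm=f_t+a\partial f-2a\theta+\sum_\pm\big(\pm2as_\pm-a\partial s_\pm-\partial_ts_\pm\big)w^\pm .$$
By (6), for $|x|\le2$ the last sum equals $2a\tanh(2\xi)f-\sum(\partial_ts_\pm)w^\pm$. Also $\partial_ts_\pm$ is $\beta a$ times a coefficient. By (13), equation (12) is therefore equivalent to
$$\sum_\pm s_\pm L^\pm=E:=-v\,\partial f+p+N,\qquad v=v_0-a,\tag{15}$$
where $v,\partial v$ are small of order 1 and $p,\partial p$ are small of order 2.

Let $P=(v+v_1)\partial+c\Lambda$. We have $\partial f=\sum s_\pm W^\pm+\sum(\partial s_\pm-s_\pm)w^\pm$. Together with (14), this shows that $BE+\sum s_\pm PW^\pm$ is small of order 2. Define
$$Q=E+\sum_\pm s_\pm B^{-1}PW^\pm .$$
Then $BQ=BE+\sum s_\pm PW^\pm+\sum(\partial s_\pm)B^{-1}PW^\pm$ is small of order 2, by Lemma 3(3).

Since $s_++s_-=1$, the two equations
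$$L^\pm+B^{-1}PW^\pm=Q$$
imply (15). Applying the invertible operator $B$ turns them into (10), with $V=a+v+v_1$ and
$$R^\pm=BQ+\nu\partial w^\pm-(\partial a)(\partial w^\pm\pm2w^\pm)+2\partial(a\theta).$$
The terms after $BQ$ are $\beta a$ times admissible maps.

**Step 4: proof of (11).** Let $W=\vartheta\mathbf e$. The bounds in this step hold with any fixed number of derivatives in $\xi$ and $\vartheta$.

We have $w=\vartheta\mathbf e$, $PW=0$ and $\theta=\vartheta\langle1\rangle$. Hence $L^\pm=O(\beta)$ and $R^\pm=BE+O(\beta)$. Moreover,
$$E-\sum_\pm s_\pm L^\pm=\frac{(u-z_t)\times\partial z}{Z_f\times\partial Z},$$
and $z_t=O(\beta a\rho)$. So it suffices to show that
$$r^{-2}\,u\times\partial z=O\big(\beta+a(\rho/r)^{1/2}\big).$$
Since $u=O(ar)$, this is clear if $|x|\ge1$ or $r\le C\rho$.

Otherwise, compare the curve with the infinite wedge $x'\mapsto|x'|e^{i(\vartheta+\operatorname{sgn}(x')\gamma/2)}$. By Lemma 2, its normal velocity vanishes for every $\vartheta$.

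* The part $|x'|\ge2$ of either curve contributes $O(\beta r)$ to $u$.
* The part $|x'|\le\rho$ of either curve contributes $O(\beta ar(\rho/r)^{3/4})$.
* For $\rho\le|x'|\le2$, the two curves have relative difference $O(\rho^2/r'^2)$.

By the kernel bounds in Steps 1 and 2, the last difference changes $u$ by at most
$$C\beta ar\int\min(1,r'/r)^{3/4}(\rho/r')^2\,d\xi'\le C\beta ar(\rho/r)^{3/4}.$$
It changes $\partial z$ by $O(\rho^2/r)$. This proves (11). ∎

## 5. Solving the system

From now on we multiply $V$, $c$ and $R$ by $\chi(t/2)$, keeping their names, and we solve (10) for all $t\in\mathbb R$. Nothing changes for $|t|\le1$. Put
$$A=a+1_{|t|\le2},\qquad\delta=\beta^{1/4}.$$

### 5.1. Norms adapted to rotation

For $0\le\eta\le\beta$ define
$$\mu_0=\frac{a^{1/2}}{1+a}+\Big(\frac\rho r\Big)^{1/4},\qquad\mu_\eta=r^{-\eta}\Big(\mu_0+\frac\eta\beta\Big).$$
These weights are moderate, and they satisfy
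$$\beta\int_r^1\mu_\eta\,\frac{dr'}{r'}\le Cr^{-\eta}\quad(\rho\le r\le1),\qquad|\partial_t\mu_\eta|\le C\beta A\mu_\eta .\tag{16}$$
The first bound follows from $\beta\,dr/r=-da/a$. For the second, in view of (4), we only need to bound $|\dot\rho/\rho|(\rho/r)^{1/4}$ for $|t|\le1$. By (3), it is at most $\beta a(\rho/r)^{1/4}$ if $\rho\ge r^2$. Otherwise it is at most $\beta^2\le C\beta a^{1/2}$.

Define
$$\|W\|_{X^k_\eta}=\sup_{t,x}\frac{|W-\theta[W](t,x)\mathbf e|_{k,x}}{\mu_\eta(t,x)},\qquad\|g\|_{F^k_\eta}=\sup_t\|g/A\|_{k,\mu_\eta}.$$
In the first norm, $\theta[W](t,x)$ is treated as a constant on the window at $x$. Since $\inf\rho>0$, both norms are finite on $L^\infty(\mathbb R;H^k)$. For each $x$ we also use the moderate weight
$$\mu^x(x')=\max\big((r'/r)^{\beta/2},(r/r')^{1/2}\big).$$

**Lemma 5.** *Let $n=\|W\|_{X^k_\eta}$ with $k\ge2$. Then for $i\ge1$,*
$$|(r\tfrac d{dr})^i\theta|\le C_i\beta\mu_\eta n,\qquad|\theta|\le Cr^{-\eta}n,\qquad\|W-\theta(x)\mathbf e\|_{k,\mu^x}\le C\mu_\eta(x)\,n.$$
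*In particular $\|W\|_{k,r^{-\eta}}\le Cn$.*

*Proof.* If $r\le1/4$, the points $\pm\lambda r$ with $1\le\lambda\le2$ lie in the windows at $\pm|x|$. So the bracket in (7) is $O(\mu_\eta n)$. If $r\ge1/4$, only points with $1/4\le|x'|\le1$ are involved. They lie in the windows at $\pm1$, and $\theta(\pm1)=0$, so the same bound holds. This proves the first estimate for $i=1$. Further derivatives in (7) can be moved onto $\varphi$, where they produce kernels of mean zero, and the same argument applies.

Integrating from $r=1$ and using (16) gives the second estimate. Integrating from $r$ to $r'$ and using moderateness gives $|\theta'-\theta|\le C\mu_\eta(x)\mu^x(x')n$. This gives the third. ∎

### 5.2. The linear problem

In this subsection, $V$ and $c$ are given functions with
$$|V-\chi(t/2)a|_{4,x}+|c|_{4,x}\le\delta A.\tag{17}$$
Put $\mathcal D=\partial_t+V\partial+c\Lambda$. We will use twice that, along any path $x(t)$ and in either time direction,
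$$\int A(s)\exp\Big(-\Big|\int_s^ta\Big|\Big)ds\le5.\tag{18}$$

**Lemma 6.** *Let $\mu$ be moderate with $|\partial_t\mu|\le C\beta A\mu$. If $h\in L^\infty(\mathbb R;L^2)$ and $(\mathcal D\pm2a)h=g$, then*
$$\sup_t\|h\|_{0,\mu}\le C\sup_t\|g/A\|_{0,\mu}.$$

*Proof.* Call the two suprema $n$ and $n_g$. Let $x(t)$ be an integral curve of $\partial_t+V\partial$, and let $y$ be the signed $\xi$-distance from $x(t)$. In the coordinates $(t,y)$ this vector field is $\partial_t+\hat V\partial_y$, where $\hat V(t,0)=0$ and $\partial_y\hat V=\partial V-\nu=O(\delta A)$.

Let $\tilde h=\chi(y/4)h$. The commutator of $\Lambda$ with a Lipschitz function is bounded on $L^2$. As $\Lambda$ is skew-adjoint, this gives $|\int\tilde h\,c\Lambda\tilde h|\le C\delta A\|\tilde h\|_{L^2}^2$. The $L^2$ energy inequality, justified by mollification, yields
$$\pm\frac d{dt}\|\tilde h\|_{L^2}\le-2a\|\tilde h\|_{L^2}+CA\mu(\delta n+n_g),$$
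with $a$, $A$ and $\mu$ evaluated at $x(t)$. Along the curve, $|\frac d{dt}\log\mu|\le a/2+C\delta A$. So the bounded function $q=\|\tilde h\|_{L^2}/\mu$ satisfies
$$\pm\dot q\le-aq+CA(\delta n+n_g).$$
Integrate from $t=\mp\infty$ and use (18). We get $n\le C(\delta n+n_g)$, and the first term on the right is absorbed. ∎

Define $(\mathcal LW)^\pm=\mathcal DW^\pm\pm2a(W^\pm\mp\theta[W])$.

**Proposition 7.** *Let $k\in\{2,3,4\}$. For each $g\in L^\infty(\mathbb R;H^k)$ there is a unique $W\in L^\infty(\mathbb R;H^k)$ with $\mathcal LW=g$. For $0\le\eta\le\beta$ it satisfies*
$$\|W\|_{X^k_\eta}\le C\|g\|_{F^k_\eta}.$$

*Proof.* Write $\mu=\mu_\eta$ and $d^\pm=W^\pm\mp\theta$. Let $n$ and $n_g$ be the two norms.

*Derivatives.* Apply $\partial^i$, with $1\le i\le k$, to the equation. This gives
$$(\mathcal D\pm2a)\partial^iW^\pm=\partial^ig^\pm+[\mathcal D,\partial^i]W^\pm\mp2[\partial^i,a]d^\pm+2a\partial^i\theta .$$
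The first commutator involves $W$ only through $\partial W$. By (4), (8), (17) and Lemma 5, the last three terms are $O(\delta A\mu n)$ in $L^2$ on each window. Lemma 6 gives
$$\sup_t\|\partial W\|_{k-1,\mu}\le Cn_1,\qquad n_1:=n_g+\delta n .\tag{19}$$

*Values.* By (19), the equation now reads, pointwise,
$$\partial_tW^\pm\pm2ad^\pm=O(A\mu n_1).$$
Let $n_0=\max_\pm\sup|d^\pm|/\mu$. Differentiating the definition of $\theta$ in time, we find
$$\partial_t\theta=-\big\langle a(s)\,(d^+(s)+d^-(-s))\big\rangle+O(A\mu n_1).$$
For $s\ge r$, moderateness gives $(a\mu)(s)\le(a\mu)(x)\,(s/r)^{-\beta/2}$. Hence
$$\langle a\mu\rangle\le a\mu\,c_\beta\int_1^\infty\beta\lambda^{-3\beta/2}\,\frac{d\lambda}\lambda=\tfrac23c_\beta\,a\mu .$$
For small $\beta$ it follows that $|\partial_t\theta|\le\frac32a\mu n_0+CA\mu n_1$. By (16), at each fixed $x$ the function $q=|d^\pm|/\mu$ then satisfies
$$\pm\partial_tq\le-2aq+\tfrac32an_0+CAn_1 .$$
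Integrating from $\mp\infty$ and using (18) gives $n_0\le\frac34n_0+Cn_1$. With (19) we obtain $n\le Cn_1$, and so $n\le Cn_g$. This also proves uniqueness.

*Existence.* First omit $\theta$. Solve the linear Cauchy problems $(\mathcal D\pm2a)W^\pm=g^\pm$ with zero data at $t=\mp t_0$, and let $t_0\to\infty$. The proof of Lemma 6, applied to $\partial^iW^\pm$ for $0\le i\le k$, gives a limit with
$$\sup_t\|W\|_{k,r^{-1/4}}\le C\sup_t\|g/A\|_{k,r^{-1/4}} .$$
Directly from its definition, $\|\theta[W]\|_{k,r^{-1/4}}\le C\beta\|W\|_{k,r^{-1/4}}$. So a Neumann series restores the term $2a\theta$. ∎

### 5.3. The nonlinear problem

**Lemma 8.** *If $\|W\|_{X^4_0}$ is small, then for $k=2,3,4$ and $0\le\eta\le\beta$,*
$$\|R[0]\|_{F^4_0}\le C\beta^{1/2},\qquad\|DR[W]H\|_{F^k_\eta}\le C\big(\beta+\|W\|_{X^4_0}\big)^{1/2}\|H\|_{X^k_\eta}.$$

*Proof.* We may assume $|t|\le2$, so that $A=1+a$. Since $R$ is small of order 2, we have $|\partial_\vartheta R[\vartheta\mathbf e]|_{4,x}\le C(\beta+|\vartheta|)A$. Combine this with (11), using $\min(p,q_1+q_2)\le q_1+\sqrt{pq_2}$ and $\beta\le C\beta^{1/2}a^{1/2}$. We get
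$$|\partial_\vartheta R[\vartheta\mathbf e]|_{4,x}\le C(\beta+|\vartheta|)^{1/2}A\mu_0 .\tag{20}$$
The same argument bounds $R[0]$.

Fix $(t,x)$, and put $\vartheta=\theta[W](x)$ and $\vartheta_H=\theta[H](x)$. Then
$$DR[W]H=DR[W](H-\vartheta_H\mathbf e)+\vartheta_H\big(DR[W]-DR[\vartheta\mathbf e]\big)\mathbf e+\vartheta_H\,\partial_\vartheta R[\vartheta\mathbf e].$$
Apply (A1) with the weight $\mu^x$, together with Lemma 5. On the window at $x$, the first two terms are at most $C(\beta+\|W\|_{X^4_0})A\mu_\eta\|H\|_{X^k_\eta}$. The third is bounded by (20), Lemma 5 and the inequality $r^{-\eta}\mu_0\le\mu_\eta$. ∎

**Proposition 9.** *For small $\beta$, system (10) has a solution on $\mathbb R\times\mathbb T$ with $\|W\|_{X^4_0}\le C\beta^{1/2}$.*

*Proof.* Consider the ball $\|W\|_{X^4_0}\le C_1\beta^{1/2}$. On it, $V[W]$ and $c[W]$ satisfy (17) when $\beta$ is small. Let $\mathcal L_W$ be the corresponding operator, and put $U=\mathcal L_W^{-1}R[W]$. By Proposition 7 and Lemma 8, the map $W\mapsto U$ preserves the ball if $C_1$ is large and $\beta$ is small.

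For two inputs $W,\tilde W$ with outputs $U,\tilde U$,
$$\mathcal L_W(U-\tilde U)=R[W]-R[\tilde W]-(V[W]-V[\tilde W])\partial\tilde U-(c[W]-c[\tilde W])\Lambda\tilde U .$$
The $F^3_0$ norm of the right side is at most $C\delta\|W-\tilde W\|_{X^3_0}$. So the map is a contraction in the $X^3_0$ metric, in which the ball is complete. ∎

The linearization of (10) at this solution is
$$\mathcal M=\mathcal L_W+\mathcal K,\qquad\mathcal KH=(DV[W]H)\,\partial W+(Dc[W]H)\,\Lambda W-DR[W]H .$$
For $k=2,3$, Lemmas 5 and 8 give $\|\mathcal KH\|_{F^k_\eta}\le C\delta\|H\|_{X^k_\eta}$. So the estimate of Proposition 7 holds for $\mathcal M$. For $\eta>0$, the weight $\mu_\eta$ is uniformly comparable to $r^{-\eta}$. Also $A$ is uniformly comparable to $1+a$. Hence
$$H\in L^\infty H^k\ \text{ and }\ \mathcal MH\in(1+a)\mathcal T^k\quad\Longrightarrow\quad H\in\mathcal T^k\qquad(k=2,3).\tag{21}$$

## 6. Smoothness

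In this section $\beta$ stays fixed while the number of derivatives grows. We write $C_*$ for uniform constants, and $C$ remains absolute.

Let $Y=\partial_t-\partial$. We have $1+V\ge\frac12(1+\chi(t/2)a)$, and $a\le C_*$ for $|t|\ge1$. Therefore $\|(1+a)/(1+V)\|_4\le C_*$. In particular, $Y$ is transverse to $\partial_t+V\partial$.

Commuting $Y^j$ with the equation produces a coefficient proportional to $j$. The next lemma provides an integrating factor for it.

**Lemma 10.** *Let $b\in\mathcal T^2$ vanish for $|t|\ge2$. There is a function $\psi$ with $|\psi|+|\partial\psi|\le C_*$ and $|(\partial_t+V\partial)\psi-b|\le\delta A$.*

*Proof.* Since $|b|\le C_*r^{-\beta/2}$, there is a uniform $r_1>0$ such that $|b|\le\delta a/2$ for $r\le2r_1$. Put $\tilde b=(1-\chi(r/2r_1))b$. For $r_2<r_1$ put $\tilde V=(1-\chi(r/r_2))V$, and solve
$$(\partial_t+\tilde V\partial)\psi_0=\tilde b,\qquad\psi_0|_{t=-2}=0 .$$
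Then $|\psi_0|\le4\sup|\tilde b|$, independently of $r_2$. Once $r_2$ is fixed, $\psi_0$ is uniformly Lipschitz in $x$.

Choose $\phi(r)$ equal to $0$ for $r\le r_2$ and to $1$ for $r\ge r_1$, with $|r\,d\phi/dr|\le2/\log(r_1/r_2)$. For $\psi=\phi\psi_0$ we have
$$|(\partial_t+V\partial)\psi-\tilde b|\le\frac{CA\sup|\psi_0|}{\log(r_1/r_2)} .$$
Take $r_2$ so small that the right side is at most $\delta A/2$. ∎

**Proposition 11.** *$Y^jW\in\mathcal T^4$ for every $j\ge0$.*

*Proof.* We show by induction on $j\ge1$ that $Y^jW\in\mathcal T^3$ and $Y^{j-1}W\in\mathcal T^4$.

We know that $W\in\mathcal T^4$. The equation gives $YW\in L^\infty H^3$, and (A3) gives $\mathcal M(YW)\in(1+a)\mathcal T^3$. So (21) proves the case $j=1$.

Let $j\ge2$, and put $H=Y^jW$ and $\underline H=Y^{j-1}W\in\mathcal T^3$.

**Step 1: two derivatives.** Apply $Y^{j-1}$ and $Y^j$ to (10). By (A3), the form of $[Y,\Lambda]$ and the induction hypothesis,
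$$H+(1+V)\partial\underline H+c\Lambda\underline H\in(1+a)\mathcal T^3,\tag{22}$$
$$\mathcal MH+jV_1\partial\underline H+c_1\Lambda\underline H\in(1+a)\mathcal T^3.\tag{23}$$
Here $V_1=YV+(1+V)\nu$ and $c_1$ lie in $(1+a)\mathcal T^3$. Each omitted term involves only $Y^iW$ with $i\le j-1$, and applies $\partial$ or $\Lambda$ only when $i\le j-2$.

By (22), $H\in L^\infty H^2$, which justifies the differentiation leading to (23). By (23) and (21), $H\in\mathcal T^2$.

Eliminating $\partial\underline H$ between (22) and (23) gives
$$\mathcal MH-bH+c_2\Lambda\underline H\in(1+a)\mathcal T^3,\qquad b=\frac{jV_1}{1+V}\in\mathcal T^3,\quad c_2\in(1+a)\mathcal T^3 .\tag{24}$$
The function $b$ vanishes for $|t|\ge2$.

**Step 2: regularization.** Let $J=(1+h\partial)^{-1}$ with $h>0$ small. The operator $hJ$ gains one derivative with bounds independent of $h$, because $h\partial J=1-J$. For any operator $\mathcal S$,
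$$[J,\mathcal S]=-hJ[\partial,\mathcal S]J.\tag{25}$$
Fix $0<\eta\le1/4$, and put $n=\sup_t\|JH\|_{3,r^{-\eta}}$, which is finite. We will bound $n$ uniformly and independently of $h$. Call a term $g$ *negligible* if, for each $\varepsilon>0$,
$$\sup_t\|g/A\|_{0,r^{-\eta}}\le\varepsilon n+C_*(\varepsilon),$$
with $C_*(\varepsilon)$ independent of $h$.

Divide (22) by $1+V$ and apply $J$. By (25) and (8),
$$\sup_t\|J\underline H\|_{4,r^{-\eta}}\le C_*(1+n).\tag{26}$$
Since $\underline H\in\mathcal T^3$, (8) then gives $|\Lambda J\underline H|_{3,x}\le C_*r^{-3\eta/4}(1+n)^{1/2}$. Hence $\partial^3J(c_2\Lambda\underline H)$ is negligible.

Let $U=\partial^3JH$. We have $[\partial,\mathcal D]=(\partial V-\nu)\partial+(\partial c)\Lambda$. So (25) and (8) give, modulo negligible terms,
$$\partial^3J\mathcal DH=\mathcal DU+3(\partial V-\nu)U-(1-J)\big((\partial V-\nu)U\big).$$
By (25) and (A3), $[J,\mathcal K]H\in(1+a)\mathcal T^3$. By (A2) and (9), $\partial^3\mathcal KJH$ is a matrix of size $O(\delta A)$ applied to $U$, plus a negligible term. The term containing $\theta[H]$ is negligible. Applying $\partial^3J$ to (24), we therefore obtain
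$$(\mathcal D\pm2a-b)U^\pm=(M_1U)^\pm+J(M_2U^\pm)+\text{negligible},\qquad|M_1|+|M_2|\le C\delta A.$$
The constant $C$ does not depend on $j$.

**Step 3: the third derivative.** Take $\psi$ from Lemma 10, and put $\tilde U=e^{-\psi}U$.

The operator $[\Lambda,e^{-\psi}]$ has a kernel bounded by $C_*|y|^{-\beta}$. Its part near $y=0$ has small norm on $L^2$. On the rest we integrate by parts once and use $H\in\mathcal T^2$. So $c[\Lambda,e^{-\psi}]U$ is negligible.

If $h(1+\sup|\partial\psi|)\le1/4$, then $e^{-\psi}Je^\psi$ is bounded by an absolute constant in our weighted norms. Lemma 6 now gives
$$\sup_t\|\tilde U\|_{0,r^{-\eta}}\le C\delta\sup_t\|\tilde U\|_{0,r^{-\eta}}+\varepsilon n+C_*(\varepsilon).$$
The first term on the right is absorbed. Since $n\le C_*(1+\sup_t\|\tilde U\|_{0,r^{-\eta}})$, a small choice of $\varepsilon$ gives $n\le C_*$.

Let $h\to0$. As $\eta$ is arbitrary, $H\in\mathcal T^3$. By (26), $\underline H\in\mathcal T^4$. This completes the induction. ∎

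**Corollary 12.** *Suppose $\rho\ge\rho_I>0$ on a compact time interval $I$. Then every derivative of $W$ is bounded on $I\times\mathbb T$, by a uniform constant that also depends on $\rho_I$.*

*Proof.* On $I$ our norms are equivalent to the usual Sobolev norms. Suppose that all $Y^jW$ are bounded in $L^\infty(I;H^k)$, as is true for $k=4$. Write (10) as
$$\partial W^\pm=\frac{R^\pm-YW^\pm-c\Lambda W^\pm\mp2a(W^\pm\mp\theta)}{1+V},$$
and apply $Y^j$. The bounds behind (A3) are pointwise in time. The operator $\Lambda$ and its commutators with $Y$ have order less than $1/2$. So every $Y^j\partial W$ is bounded in $H^{k-1/2}$, and hence every $Y^jW$ is bounded in $H^{k+1/2}$. A second use of the formula gives $H^{k+1}$. Induction on $k$, with $\partial_t=Y+\partial$, finishes the proof. ∎

## 7. Proof of Theorem 1

Fix $\beta$ small enough for Sections 2–6. After the rescaling of Section 2.1, the interval $[-T,T]$ lies in $[-\frac12,\frac12]$. Modify $\tau$ outside $[-\frac12,\frac12]$ so that $\tau=1$ for $|t|\ge1$.

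We have $|\partial_t^ne^{-1/\tau}|\le C(n,\tau)\,\tau^{-2n}e^{-1/\tau}$. Hence $|\partial_t^n\rho|\le C(n,\eta,\tau)\,\rho_0^\eta\rho^{1-\eta}$. For small $\rho_0$, the functions $\rho_\varepsilon=\rho+\varepsilon$ with $0<\varepsilon<\beta/2$ therefore satisfy (3), with constants independent of $\varepsilon$.

Let $W_\varepsilon$ be given by Proposition 9. By Proposition 4, the corresponding curves $z_\varepsilon$ solve (2) for $|t|\le1$. By (5) they are embedded and lie in the open right half-plane. For $\sigma=1$, the curves $\pm z_\varepsilon$ bound two disjoint patches that solve (1), in the original time variable. For $\sigma=0$, we return to the fixed frame by a translation with the bounded velocity $\beta\oint|z'|^{-\beta}dz'$, and obtain a single patch that solves (1).

**The limit.** By (4), (5) and Proposition 11, the curves $z_\varepsilon$ are uniformly Lipschitz in $(t,x)$. A subsequence converges uniformly to a curve $z$ that satisfies (5). By Proposition 11, we may assume that $W_\varepsilon$ converges with three $x$-derivatives, locally uniformly away from the set $\{x=0,\ \rho(t)=0\}$. The bounds of Proposition 9 and Lemma 5 pass to the limit.

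The indicator functions converge in $C_tL^1$. The kernel in (1) is locally integrable, so the velocities converge uniformly. The limit is therefore a weak solution. By Corollary 12, $z$ is $C^\infty$ on $\{t:\rho(t)>0\}\times\mathbb T$. Since $\|f\|_5\le C\beta^{1/2}$, the curve is bounded in $C^4$ away from $x=0$, uniformly in time.

**Curvature and distance.** The curvature $|\partial z\times\partial^2z|/|\partial z|^3$ is at most $C/r\le C/\rho$. The formula for $Z$ shows that at $x=0$ it equals $(\sqrt2+O(\beta^{1/2}))/\rho$. The chord-arc bound follows from (5).

In case (b), the inequalities $\operatorname{Re}z\ge r/C$ and $|z(t,0)|\le\rho$ give the bounds on the distance. They also show that the patches touch exactly when $\rho=0$, and then only at the origin.

**The corner.** Let $\rho(t)=0$. Near $x=0$ we then have $r=|x|$ and $\mu_0\le\beta^{-1/2}|x|^{\beta/2}$. By Lemma 5, $d\theta/dr$ is integrable at $0$, so $\theta$ has a limit $\theta_*$ there. The same lemma gives
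$$|w-\theta(x)\mathbf e|_{5,x}\le C\mu_0(x)\longrightarrow0\qquad(x\to0).$$
For small $\pm x>0$ we have $f=w^\pm$ and $z=|x|e^{\pm i(\gamma/2+f)}$. Thus $f\to\pm\theta_*$ and $xf_x\to0$ as $x\to0^\pm$. The two sides of the boundary are therefore $C^1$ up to the vertex, and they leave it in the directions $\theta_*\pm\gamma/2$. The interior angle is the angle $\gamma$ of Lemma 2. ∎
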